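\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newcommand{\C}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}

\begin{document}
\title{Forbidden Induced Subgraphs and\\ Decidability of Well-Quasi-Ordering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study classes of graphs given by finitely many forbidden induced subgraphs.
We prove that it is decidable whether such a class is well-quasi-ordered (wqo) by the
induced subgraph relation, and that if it is not, then it contains an infinite antichain
obtained by pumping a single graph. The proof applies to all binary relational structures.
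In particular, it solves the decision problem of Cherlin and Latka for tournaments and the
corresponding problem for finitely based permutation classes. Labelled
well-quasi-ordering is shown to be decidable as well.
\end{abstract}

\section{Introduction}
A quasi-ordered set is {\it well-quasi-ordered} (wqo) if every infinite sequence $x_1,x_2,\ldots$
in it has a pair $i<j$ with $x_i\le x_j$. For finite graphs under the induced subgraph relation,
this means that there is no infinite {\it antichain} of pairwise incomparable graphs. A class is
{\it labelled wqo} (lwqo) if it stays wqo when vertices receive labels from an arbitrary wqo
and embeddings are not allowed to decrease labels.

For classes closed under taking subgraphs, Ding \cite{Ding} showed that only two antichains need
to be tested. For induced subgraphs, one forbidden graph gives a wqo class precisely when it is an
induced subgraph of $P_4$ \cite{Dam}, but two forbidden graphs already require many separate
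arguments \cite{KL,DLP}. This leads to the following question: is there an algorithm
which, given a finite list of forbidden structures, decides whether the class they define is wqo?
For tournaments, the question arose from the classification of homogeneous directed graphs, and
Latka \cite{Latka} and Cherlin and Latka \cite{CL} solved the cases of one and two forbidden
tournaments. The general problem is surveyed in \cite{Cherlin}.

Atminas, Lozin and Moshkov \cite{ALM} solved the analogous problem for factors of words. They, and
Atminas and Brignall \cite{AB}, who treated classes of finite distinguishing number, conjectured that
antichains of a periodic nature suffice for graphs. The closest results to ours concern
labelled graphs. Dumas and Lopez \cite{DL} showed that lwqo is decidable for classes presented as MSO
interpretations of trees, and Duron, M\"ahlmann and Toru\'nczyk \cite{DMT} proved that hereditary
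lwqo classes have bounded clique-width. These results do not decide either property from a list of
forbidden graphs, and the two properties differ for finitely defined classes \cite{BEV}.

In the present paper we answer the question positively for every finite signature of unary and binary
relations (Theorem~\ref{main}). This includes graphs, tournaments and permutations, the last being
viewed as pairs of linear orders. We give no bound on the running time.

Our starting point is a construction of Korpelainen and Lozin \cite{KL}. They record two linear orders
by chain graphs and join them by a matching. The matching can be rewired without creating a small
forbidden subgraph, and a zigzag wiring gives an antichain. We apply such rewiring to long sequences of
matchings and chain graphs in an arbitrary finitely defined class. These sequences, called tracks
below, are the patterns of Brignall and Cocks \cite{BC} used in \cite{DMT}.
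Section~\ref{neg} shows that rewiring always leads to one kind of obstruction, which we call a lock.
Section~\ref{pos} shows that a class without locks is wqo and has a finite certificate of this.

\medskip
For distinct vertices $u,v$ of a structure $G$, let $G(u,v)$ be the isomorphism type of the ordered
pair $(u,v)$. These types form a finite set $\Sigma$, and $\overline{G(u,v)}=G(v,u)$. A vertex $z\ne u,v$
{\it distinguishes} $u$ and $v$ if $G(z,u)\ne G(z,v)$. The {\it type of $u$ over} a set $Z\not\ni u$ is
the function $z\mapsto G(z,u)$ on $Z$. Classes are closed under induced substructures, and an infinite
structure belongs to a class if all its finite substructures do. Throughout, $\C$ is a class defined by
forbidden structures with at most $k$ vertices, where $k\ge2$.

A {\it scheme} on $G$ is a function $c:V(G)^2\to\Sigma$. Its {\it reverse} is
$c^*(u,v)=\overline{c(v,u)}$. There is an {\it arc} $u\to v$ if $u\ne v$ and $G(u,v)\ne c(u,v)$. Clearly,
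\begin{equation}\label{P}
\parbox{.85\textwidth}{if $u$ distinguishes $v$ and $v'$, and $c(u,v)=c(u,v')$, then $u\to v$ or $u\to v'$.}
\end{equation}
A scheme has {\it $K$ letters} if it depends only on a partition of $V(G)$ into at most $K$ parts, as
in letter graphs \cite{Pet}. A {\it $K$-path} is a sequence of distinct vertices $v_1,\ldots,v_n$ with a
$K$-letter scheme such that, for $i<j$, we have $v_i\to v_j$ exactly when $j=i+1$. Every shortest
directed path of a $K$-letter scheme is a $K$-path. A class is {\it short} if, for each $K$, its
$K$-paths have bounded length.

\section{Not well-quasi-ordered classes}\label{neg}

\subsection{A class containing a lock is not WQO}

\begin{dfn}
A {\it periodic path} of period $p$ is a structure $P$ on $\Z$ with a scheme $c$ depending only on residues
modulo $p$, such that $i\mapsto i+p$ is an automorphism and, for $i<j$, we have $i\to j$ exactly when $j=i+1$.
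\end{dfn}
The period is part of the data, and any multiple of it may be used instead. In $P$,
\begin{equation}\label{next}
\parbox{.85\textwidth}{the vertices $i$ and $i+p$ are distinguished by $i-1$ and by $i+p+1$, but by no
vertex outside $[i-1,i+p+1]$.}
\end{equation}
A class containing $P$ is not lwqo. Indeed, label the intervals $[0,np]$ by residues and mark their first
and last vertices. An embedding $f$ between them satisfies $f(i+1)\le f(i)+1$, so they form an antichain.

\begin{dfn}
A {\it $P$-segment} in $G$ is a copy $(q_a,\ldots,q_b)$ of an interval of $P$. A vertex outside it
{\it disturbs} the position $i\in[a,b-p]$ if it distinguishes $q_i$ and $q_{i+p}$. Positions other than $a$ and
$b-p$ are {\it interior}. The segment is
\begin{itemize}
\item {\it long} if $b-a\ge\lambda:=(k+2)(p+1)$;
\item {\it bare} if no interior position is disturbed;
\item {\it pendant} if it is bare and one of $a$, $b-p$ is undisturbed;
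\item a {\it lock} if it is long and bare, is not pendant, and extends to no longer bare segment.
\end{itemize}
We say that $\C$ {\it has a lock} if some finite member contains one.
\end{dfn}

Subsegments of bare segments are bare. By (\ref{next}), a long bare segment has a bare extension to the
right if and only if exactly one vertex disturbs $b-p$ and this vertex continues the copy of $P$.

A long bare segment of $G\in\C$ can be {\it pumped}: change its length by a multiple of $p$, keeping it long,
and let outside vertices see its ends as before and its other vertices periodically. The result is in $\C$.
To see this, mark any $k$ vertices and both ends. Reduce each gap greater than $p+1$ between marked vertices of the
segment, modulo $p$, to a number in $[2,p+1]$. Then enlarge one gap of size at least 2 to restore the original
length. This embeds the marked vertices in $G$. Pumping preserves locks.

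\begin{thm}\label{lock}
If $G\in\C$ contains a lock, then the structures obtained by pumping it include an infinite antichain.
\end{thm}
\begin{proof}
Otherwise they include an infinite chain of embeddings $G_0\to G_1\to\cdots$ of increasing sizes. Consider
the substructures of the pumped structures that use no $p+2$ consecutive vertices of the lock. They consist of
boundedly many outside and end vertices together with a sequence of short runs, so they form an lwqo class by Higman's
lemma \cite{Hig}. This class does not contain $P$, so we may assume that it does not contain $G_0$.

Thus, for every $j$, some $p+2$ vertices of $G_0$ are mapped to consecutive vertices of the lock of $G_j$. Choose $j<j'$
for which this tuple and its residues agree, and for which its distances to both ends of the lock do not decrease.
Let the two locks be $(q_a,\ldots,q_b)$ and $(q'_{a'},\ldots,q'_{b'})$. The embedding $f:G_j\to G_{j'}$
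satisfies $f(q_i)=q'_{i+t}$ on an interval $[x,y]$ with $y-x\ge p+1$, where $p\mid t$, $a'\le a+t$ and $b+t\le b'$.

If $y<b$, then $f(q_{y+1})$ distinguishes $q'_{y+t-p}$ and $q'_{y+t}$. By bareness, (\ref{next}) and injectivity,
it equals $q'_{y+t+1}$. The same holds on the left, so $f(q_i)=q'_{i+t}$ on all of $[a,b]$. The second lock is
longer, say $b+t<b'$. Then every vertex disturbing $b-p$ is mapped to $q'_{b+t+1}$. Such a vertex exists, so
it is unique and continues the copy of $P$. This contradicts the maximality of the lock.
\end{proof}

A $K$-path with a fixed table for its scheme is described by a word with one symbol per vertex. So is a $P$-segment
together with at most two outside vertices. The words describing members of $\C$ form a regular language,
because an occurrence of a forbidden structure consists of factors of total length at most $k$. By the pumping lemma, a finitely
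defined class which is not short contains a periodic path.

\begin{lem}\label{nolock}
Suppose $\C$ has no lock, and let $P\in\C$ be a periodic path.
\begin{itemize}
\item[(a)] For every sufficiently divisible period $p$ there is $d$ such that the disturbed interior positions
of any $P$-segment in a member of $\C$ differ by at most $d$.
\item[(b)] The scheme of $P$ satisfies $c\ne c^*$.
\end{itemize}
Moreover, if $\C$ has no lock, every subclass of $\C$ containing no periodic path is short.
\end{lem}
\begin{proof}
(a) Consecutive disturbed interior positions $i<i'$ satisfy $i'-i<\lambda$. Otherwise $(q_i,\ldots,q_{i'+p})$ is
long and bare, and each of its end positions is disturbed by two vertices, so it is a lock.

Let an automaton with $s$ states recognize the words of segments with one outside vertex $z$, and let $p$ be a period divisible
by $s!$. If $z$ disturbed two interior positions differing by more than $p+s+1$, then pumping the word
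between them would create arbitrarily long undisturbed stretches. This is impossible. Considering two outside
vertices at a time, we obtain $d=\lambda+2(p+s+1)$.

(b) If $c=c^*$, close a long interval of $P$, of length divisible by $p$, into a cycle. Any $k$ of its vertices embed in $P$, so the cycle is in $\C$.
All its vertices but one form a lock.

For the last statement, take a very long $K$-path in the subclass. It has a long factor $F$ each of whose letters
occurs three times before $F$ and three times after $F$. Pump a factor of bounded length $p$ in the middle of $F$. This gives a
member of $\C$ with a long bare $P$-segment, where $P$ belongs to a finite set depending only on $K$. Extend it, as a bare segment, as far as
possible along $F$. If it stops inside $F$, its end position is disturbed either by the next vertex of the path or by two
more distant vertices with the same letter. In both cases it has no bare extension there. As it is not a lock, it
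reaches an end of $F$. Hence about half of $F$ is a $P$-segment. If the subclass is not short, it therefore contains one of the
finitely many paths $P$.
\end{proof}

\subsection{A class containing a thick spiral is not WQO}

\begin{dfn}
Let $\tau$ be an automorphism of $G$ with infinite orbits such that $c(u,v)=\lim_{n\to+\infty}G(u,\tau^nv)$ exists
for all $u,v$. We call $G$ a {\it spiral} if this scheme has a directed path from some $v$ to some $\tau^nv$ with $n>0$.
Call $u,v$ {\it ordered} if $c(u,v)\ne c^*(u,v)$. The spiral is {\it thick} if, for each ordered pair, one of its two
vertices is ordered with vertices from infinitely many orbits.
\end{dfn}

\begin{lem}\label{spiral}
Every spiral contains a periodic path. If $\C$ contains a thick spiral, then $\C$ has a lock.
\end{lem}
\begin{proof}
Keep the finitely many orbits meeting the given path. The power of $\tau$ gained along an arc is bounded above. Hence,
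among directed walks from a vertex $v$ to a translate $\tau^nv$, there is one maximizing the ratio of $n$ to its length.
Concatenate its translates. A repeated vertex or a forward shortcut would improve the ratio, so we obtain a periodic path $P$.

Suppose the spiral is thick and $\C$ has no lock. By Lemma~\ref{nolock}(b), some $z$ whose orbit avoids $P$ is ordered
with a vertex of $P$. For every period, $z$ disturbs some position of $P$, and its translates disturb arbitrarily distant
positions. This contradicts Lemma~\ref{nolock}(a).
\end{proof}

We shall build spirals from families of parallel copies of a structure.

\begin{dfn}
An {\it $l$-frame} is a structure $D$ with schemes $c_1,\ldots,c_l$. Its {\it blow-up} has vertex set $D\times\Q^l$,
and $(u,x)$ is a {\it copy} of $u$. The type of $((u,x),(v,y))$ is $D(u,v)$ if $x=y$. Otherwise let $i$ be largest with
$x_i\ne y_i$. The type is then $c_i(u,v)$ if $x_i<y_i$ and $c_i^*(u,v)$ if $x_i>y_i$.

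For $u\ne v$, let $\Sigma_i(u,v)$ be the set of types between copies of $u$ and $v$ whose coordinates above $i$ agree.
Write $u\sim_iv$ if $|\Sigma_i(u,v)|>1$, and $u\to_iv$ if $\Sigma_{i-1}(u,v)\ne\{c_i(u,v)\}$.

A {\it frame} is a 1-frame, and a {\it track} is a frame in which $\sim_1$ is a path. An $l$-frame {\it over $Z$} has an additional set $Z$ of vertices,
none of which distinguishes two copies of the same vertex. An $l$-frame belongs to a class if its blow-up, together with $Z$, does.
\end{dfn}

An $l$-frame can be viewed as the frame $(D\times\Q^{l-1},c_l)$. Every tree in $\sim_l$ lifts to this frame, by choosing the lower coordinates one vertex at a time.
In particular, induced paths of $\sim_l$ give tracks.

If $u\sim_iv$, then each copy of $u$ distinguishes two copies of $v$ which agree with it above $i$ and are arbitrarily close to it
in coordinate $i$. Suppose a scheme treats such copies of $v$ alike. By (\ref{P}), we can then {\it follow} any walk of $\sim_i$ by a
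directed walk, changing coordinate $i$ arbitrarily little and higher coordinates not at all. Following a track with $K$
letters gives a $K$-path.

Let $\mathcal V$ be an ultrafilter on a set of maps $\phi:E\to D$. The {\it derived} $(l+1)$-frame on $E$ has as its
structure and first $l$ schemes the $\mathcal V$-limits of those of $D$, and
$$c_{l+1}(u,v)=\lim_{\phi\to\mathcal V}\ \lim_{\psi\to\mathcal V}c_l(\phi u,\psi v).$$
Elements with the same image for almost all $\phi$ are identified, and types over $Z$ are also defined by limits. Every finite part of the new blow-up embeds in the old one over any finite
part of $Z$: choose maps $\phi_1,\phi_2,\ldots$ successively and place their images in successive intervals of coordinate $l$.

\medskip
Now we describe the rewiring. Put $L=k+3$. A {\it tube} in a member of $\C$ consists of disjoint sets $A_1,\ldots,A_L,Y$ such that
\begin{itemize}
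\item all pairs in $A_i\times A_j$ have the same type whenever $|i-j|\ge2$;
\item no vertex of $Y$ distinguishes two vertices of $A_i$ for $1<i<L$.
\end{itemize}
Fix a track $S$ on $1,\ldots,L$. A {\it bundle} is a linearly ordered family of tuples from $A_1\times\cdots\times A_L$ which are related
to each other as successive copies of $S$.

Two bundles indexed by the same ordered set $I$ can be {\it glued}. Take $Y$ together with $S\times I$. Let $Y$ see layer 1 as in the
first, or {\it left}, bundle and layer $L$ as in the second, or {\it right}, bundle. On the other layers they agree. The result is in $\C$.
Indeed, any $k$ vertices miss a layer $i$ with $1<i<L$, and we embed them using the left bundle before $i$ and the right bundle after $i$.

We consider three kinds of frames embedded in a tube.
\begin{itemize}
\item A {\it loop} consists of tuples $s,t$ and a $\sim_1$-walk from $s_L$ to $t_1$ through $Y$. The copies of $s$, taken in increasing or decreasing order, form a
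bundle, and so do those of $t$.
\item A {\it right bridge} is defined in the same way, except that the walk goes from $s_L$ to $t_L$ and the two bundles, one after the other, form a single bundle.
\item A {\it right turn} consists of tuples $s^x$ ($x\in\Q$) and a directed walk through $Y$ from $s^x_L$ to $s^y_L$ for some $x<y$. All copies of all the
$s^x$, ordered first by copy and then by $x$, form a bundle.
\end{itemize}
Left bridges and left turns use layer 1 in place of layer $L$.

\begin{lem}\label{glue}
Suppose a tube has a loop, or has a bridge or a turn on each side, the two being parts of one frame up to reversal of their schemes. Then $\C$ has a lock.
\end{lem}
\begin{proof}
For a loop, discard copy number 0 and glue copy $x$ of $t$, on the left, to copy $\pm2x$ of $s$, on the right. The sign is chosen to preserve the order.
Following the circuit twice leads from copy 1 of a vertex to copy $\theta$ of it, where $\theta$ is close to 4. Multiplication by $\theta$ makes the glued structure a spiral.

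In the other cases, restrict the left and right parts to disjoint open intervals of copies, and renumber each interval by $\Q$. Types between the two parts then
do not depend on the copies. For two bridges, discard 0 and glue the first halves by $x\mapsto\pm x$ and the second halves by $x\mapsto\pm2x$. The previous argument applies.

For two turns, take $I=\Q$. Follow $S$ from $(L,1)$ to some $(1,x)$, and from $(1,x+1)$ to some $(L,\theta)$, with $x$ close to 1 and $\theta$ close to 2.
Cut $\Q$ at an irrational coset of $\theta\Z$, leaving 0 and 1 in one piece. Identify the pieces periodically with the integer copies of the right turn, so that its walk
leads from $(L,0)$ to $(L,1)$. Attach the left turn similarly, with its walk leading from $(1,x)$ to $(1,x+1)$. Let $\tau$ add $\theta$ in $I$ and 1 to the copy numbers
of the turns. All the arcs used are arcs of the limit scheme, and they lead from $(L,0)$ to $\tau(L,0)$.

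For a left bridge and a right turn, $I$ is the sum of two copies of $\Q$, parametrized by the copy numbers of the bridge. Attach the turn to both halves, using
two successive intervals of its copies. Argue as for two turns, passing from one half to the other through the bridge. If a half is ordered decreasingly, then $\tau$ lowers the
copy numbers of its turn. This reverses the scheme, and hence all arcs, so the walk of the turn again increases the parameter. The remaining case is symmetric.

In each case we keep a dense set of copies of every vertex of $S$ and of every vertex used in $Y$, so the spiral is thick. Now apply Lemma~\ref{spiral}.
\end{proof}

\begin{cor}\label{cycle}
If $\C$ has no lock, then in its $l$-frames $\sim_l$ has no induced cycle with more than $L$ vertices.
\end{cor}
\begin{proof}
The copies of $L$ consecutive vertices of such a cycle are the layers of a tube, and the copies of the others form $Y$. Lift a walk once around the cycle. If $s$ is its initial $L$-tuple, the
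lift ends at the first vertex of a translate $t$ of $s$. This is a loop.
\end{proof}

We need one more rewiring. In an $l$-frame of $\C$, let $W$ be a finite path of $\sim_{l-1}$, and measure distances in the graph $(W,\sim_l)$. Let $Q$ be a shortest path between the ends of $W$.
Let the {\it height} $h$ be the distance from $Q$, and fix $r\ge1$. An {\it excursion} is a subpath of $W$ whose ends have height $r$ and whose nonempty interior is higher. It is {\it tight} if its ends lie on a
closed $\to_l$-walk using only vertices of the excursion of height at most $r+k+1$.

\begin{lem}\label{tight}
Suppose $\C$ has no lock. The vertices of height at most $r+k+1$ in one excursion are within distance $3L$ of each other. The ends of all excursions that are not tight are within distance $L$ of each other.
\end{lem}
\begin{proof}
Consider two nonadjacent vertices of height $r$ with neighbours in the same component of $\{h>r\}$. Shortest paths between them through this component and through $\{h<r\}$ form an induced cycle.
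By Corollary~\ref{cycle} their distance is less than $L$. The first statement follows by descending to height $r$. For the second, it suffices to rule out two
excursions $E_1,E_2$, neither of them tight, whose interiors lie in different components.

Name the ends $u_i,v_i$ of $E_i$ so that $v_i\notin I_i$, where $I_i$ is the set reachable from $u_i$ by $\to_l$ inside $E_i\cap\{h\le r+k+1\}$. Since $\sim_{l-1}$ implies $\to_l$, the first
interior vertex is in $I_i$ and the last is not. Consider all copies of the interior of $E_i$ with one fixed value of coordinate $l$. To {\it stretch} this set over $[y,y+1]$, keep its internal types. Towards all other vertices, let it behave
as if the vertices over $I_i$ had coordinate $l$ equal to $y$, and the rest had it equal to $y+1$. Following $E_i$ through the stretched set leads from a copy of $u_i$ at $y$ to a copy of $v_i$ at $y+1$.

Take all copies of $\{h\le r\}$. Inside them, follow walks from $v_1$ at 1 to $u_2$ at some $x$, and from $v_2$ at $x+1$ to $u_1$ at some $\theta$ close to 2. For $n\in\Z$, add the interior of $E_1$ stretched over $[n\theta,n\theta+1]$ and
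that of $E_2$ stretched over $[n\theta+x,n\theta+x+1]$. Add also ordinary copies of each interior at all coordinates outside its intervals. A suitable translation, by $\theta$ in coordinate $l$, makes this a thick spiral with scheme $c_l$.

It remains to see that the spiral is in $\C$. Any $k$ vertices miss a height $t\in[r+1,r+k+1]$. Place the stretched vertices below height $t$ at the coordinates just described, and those above $t$ at the right ends of their intervals.
This is an embedding in the blow-up, because no $\to_l$-arc leaves $I_i$ within $E_i$ below height $t$, and no $\sim_l$-edge crosses height $t$. Lemma~\ref{spiral} now gives a lock.
\end{proof}

\subsection{Properties of short classes}\label{shortsec}
In this subsection $\X$ is an arbitrary short class.

\begin{lem}\label{ball}
For each $R$ there is $K(R)$ with the following property. In any $l$-frame over any set $Z$ in $\X$, a ball of radius $R$ in $\sim_l$ has at most $K(R)$ types over $Z$, and $c_l$ has $K(R)$ letters on it.
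\end{lem}
\begin{proof}
By lifting a tree we may assume that $l=1$. The second assertion follows from the first by adding an earlier and a later copy of the frame to $Z$.

Suppose the number of types in a ball with centre $o$ is unbounded. Repeatedly splitting the set of types gives long sequences $u_j$ in the ball and $z_j\in Z$ such that $z_j$ distinguishes $u_j$ from every later $u_{j'}$.
Join each $u_j$ to $o$ by a shortest path. By Ramsey's theorem and compactness, we may assume that $j$ ranges over $\Q$ and that all data depend only on the order of the indices. After replacing $o$ by the last common vertex,
the paths meet only in $o$. The $z_j$ are distinct.

Translation of $j$ and of the copy number by positive amounts is an automorphism of the blow-up. Its limit scheme is independent of these amounts, and of indices and copy numbers. From $(u_0,0)$, follow the paths through $o$ to a copy of $u_1$.
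This vertex distinguishes $z_1$ from $z_{1-\varepsilon}$, and each $z_j$ distinguishes $(u_j,1)$ from $(u_{j+\varepsilon},1)$. By (\ref{P}) we reach $(u_j,1)$ for some $j>0$. So $\X$ contains a spiral, and hence a periodic path, a contradiction.
\end{proof}

A {\it module} of a colouring is a coloured set $C$ such that no vertex outside $C$ distinguishes two vertices of $C$ of the same colour.

\begin{lem}\label{module}
For all $K,m$ there is $n$ with the following property. Let $V_1\subseteq\cdots\subseteq V_n$ be subsets of $G\in\X$ such that each $V_a$ has at most $K$ types over the complement of $V_{a+1}$. Then there are $a_0<\cdots<a_{m+2}$ such that, if $V_{a_{m+1}}$
is coloured by types over the complement of $V_{a_{m+2}}$, then every colour occurs in $V_{a_0}$ and there are modules $C_i$ with $V_{a_i}\subseteq C_i\subseteq V_{a_{i+1}}$ for $1\le i\le m$.
\end{lem}
\begin{proof}
By Ramsey's theorem, pass to a long subsequence $V_0,\ldots,V_s$ in which the number of types of $V_a$ over the complement of $V_b$ is the same for all $a<b$. Colour $V_{s-1}$ by types over the complement of $V_s$. Each colour has a
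representative in $V_0$. Write $\hat v$ for the representative of $v$. If $v\in V_a$, then no vertex outside $V_{a+1}$ distinguishes $v$ and $\hat v$.

For $w\notin V_0$ put $c(v,w)=G(\hat v,w)$. This rule uses at most $K|\Sigma|^K$ letters, and arcs from $V_a$ end in $V_{a+1}$. Since $\X$ is short, the set reachable from $V_a$ lies in $V_{a+t}$ for some $t$ depending only on $K$. This set is a module.
\end{proof}

A {\it stage} is a pair $(Z,\J)$, where $Z$ is a finite structure and $\J$ is a family of members of $\X$ containing $Z$, closed under deleting vertices outside $Z$. We require that $\J$ contain arbitrarily long tracks over $Z$, and
that each type over $Z$ occurring in $\J$ occur on all sufficiently long such tracks. The second requirement can always be met by deleting all vertices of some types. A stage $(Z',\J')$ {\it refines} $(Z,\J)$ if $Z\subseteq Z'$ and deleting
$Z'\setminus Z$ maps $\J'$ into $\J$. Restriction then maps the types of $\J'$ onto those of $\J$. The next proof adapts the path argument of Gy\'arf\'as \cite{Gy}.

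\begin{lem}\label{stage}
Every stage has a refinement with more types.
\end{lem}
\begin{proof}
Suppose $(Z_1,\J_1)$ does not. We construct successive refinements $(Z_m,\J_m)$ with $Z_{m+1}=Z_m\cup\{z_m\}$. At step $m$ we have, within $\X$, an infinite track $q_1,q_2,\ldots$ of $\J_m$ and a vertex $z_m$ which distinguishes
two copies of $q_1$ but no two copies of another $q_i$. Initially $z_1$ is a copy of the first vertex of an infinite track.

The finite parts of the blow-up of $q_2,q_3,\ldots$ over $Z_{m+1}$ give a stage $(Z_{m+1},\J_{m+1})$ after some types are deleted. Call a vertex {\it good} if its type occurs in this stage, and {\it bad} otherwise. By assumption, each type of $\J_m$ has exactly one good extension.
If $q_2,q_3,\ldots$ are all good, let $z_{m+1}$ be a bad copy of $q_1$. Otherwise we show that the finite parts of this blow-up contain arbitrarily long tracks whose first vertex is their only bad one. Compactness then gives an infinite such track, and we let $z_{m+1}$ be a copy of its first vertex.

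This is clear unless every $q_i$ is within a bounded distance of a bad one. In that case, embed many copies of a long good track. To the first vertex $y$ of each copy attach a binary tree of bounded depth with bad leaves, in which siblings are
copies of the same $q_i$ distinguished by their parent. Choose all coordinates very close to that of $y$. Then each tree meets, or has siblings distinguished by, only boundedly many of the other enlarged copies. By Ramsey's theorem and (\ref{P}), the
good track is connected to a bad vertex in some frame. By Lemma~\ref{ball} and shortness, the track has large diameter in that frame. Take a shortest path from the track to a bad vertex. Its union with the track contains the required induced path.

The type of $z_j$ over $Z_m$ occurs in $\J_m$ if $m<j$, but not if $m=j>1$. Hence $G(z_m,z_j)$, for $j\ge m+2$, is a function $g_m$ of the type of $z_j$ over $Z_1$, and this rule fails for $j=m+1$. There are finitely many such functions.
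So $z_1,z_2,\ldots$ is an infinite $K$-path for some $K$, a contradiction.
\end{proof}

\subsection{A class with long tracks in a short subclass is not WQO}
Throughout this subsection we suppose, for contradiction, that $\C$ has no lock and has a short subclass $\X$ with arbitrarily long tracks.

By Lemma~\ref{stage} there are successive refinements $(Z_n,\J_n)$ with at least $n$ types. Put $Z=\bigcup Z_n$. Call an $l$-frame over $Z$ {\it admissible} if its restriction to each $Z_n$ is in $\J_n$. An infinite admissible track exists by compactness, and derived frames of
admissible frames are admissible. Choose $N(\rho)\ge L$ so that every admissible track with $N(\rho)$ vertices has more than $8K(\rho+2L)$ types over $Z$.

\begin{claim}\label{gap}
In an admissible $l$-frame, take at most eight balls of radius $\rho$ in $\sim_l$, and some $\sim_l$-paths which all have the same sequence of types as one admissible track with at least $N(\rho)$ vertices. Then there are $L$ consecutive positions at which
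no vertex of these paths is in or adjacent to a ball.
\end{claim}
\begin{proof}
Otherwise all types of the track occur in eight balls of radius $\rho+2L$, contradicting Lemma~\ref{ball}.
\end{proof}

Fix a finitely additive, translation-invariant probability measure $\mu$ on all subsets of $\N$, and an ultrafilter $\U$ whose members have positive measure. For an admissible track on $\N$ with scheme $c$, define for $u,v\in\Z$
$$\alpha(u,v)=\lim_{a\to\U}c(a+u,a+v),\qquad \beta(u,v)=\lim_{a\to\U}\ \lim_{b\to\U}c(a+u,b+v).$$
Put $L_1=N(1)+2$ and $L_0=2L_1+N(L_1)$.

\begin{lem}\label{flat}
On every interval of $L_0$ integers, $\beta$ differs from both $\alpha$ and $\alpha^*$.
\end{lem}
\begin{proof}
Suppose not. Reversing $c$ does not change $\beta$, so assume that $\beta=\alpha$ on such an interval. We call its elements {\it layers}, and its translate by $a$ the {\it window} $a$. We consider only sets $A\in\U$ whose windows are pairwise far apart and isomorphic as frames, and satisfy
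$$c(a+u,a+v)=\lim_{b\to\U}c(a+u,b+v)=\alpha(u,v).$$
Let $W$ be the set of the first $L_1$ or of the last $L_1$ layers, and let $W^\circ$ be $W$ without its ends. A position $z\in\N$ {\it splits} the layer $u$ on $A$ if $c(z,a+u)$ is not constant for $a\in A$.

\begin{claim}\label{split}
There is $A\in\U$ such that, for both choices of $W$, any two positions leave $L$ consecutive layers of $W^\circ$ unsplit on $A$.
\end{claim}
\begin{proof}
Otherwise, for one choice of $W$, each $A\in\U$ has a counterexample. It consists of positions $z,z'$ and, for each layer they split, two windows from $A$ that show this. Derive a 2-frame by an ultrafilter on counterexamples under which all these windows converge to $\U$. The windows then have the same types over $Z$ and the same values of $c_2$.
At each split layer, one of its two windows therefore has a vertex equal or $\sim_2$-adjacent to $z$ or $z'$. This contradicts Claim~\ref{gap}.
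\end{proof}

Put $f_z(a)=(c(z,a+u))_{u\in W}$ and $A_z=\{a\in A: f_z(a)\ne\lim_{b\to\U}f_z(b)\}$. Write $b\Rightarrow a$ if some $z$ has $a\in A_z$ and $f_z(a)\ne f_z(b)$. A {\it defect} is a pair with $a\Rightarrow b\Rightarrow a$.

\begin{claim}
For one choice of $W$, some $A\in\U$ has no defect.
\end{claim}
\begin{proof}
Otherwise, for each choice take an ultrafilter on defects $(a,b)$, with witnesses $z,z'$, under which $a$ and $b$ converge to $\U$. Derive a 2-frame by the product of these two ultrafilters, and view it as a frame with scheme $c_2$.

Let $z$ witness $b\Rightarrow a$, and give it a very small first coordinate. It has arcs to all later copies of some vertex of $a+W$. It also distinguishes the later copies of corresponding vertices of $a+W$ and $b+W$, on which $c_2$ agrees. So it receives arcs from the later copies of one of them. The same holds for $z'$ with $a$ and $b$ exchanged.
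Hence, for one of the two windows, say $a$, a directed walk leads from a copy of $a+W$ to a copy with arbitrarily larger first coordinate. It uses only $z$, $z'$, $a+W$ and $b+W$.

We obtain such a window for each choice of $W$, and the vertices used lie in eight balls of radius $L_1$. By Claim~\ref{gap}, there are $L$ consecutive middle layers at which both windows are disjoint from and nonadjacent to these balls. Their copies form a tube, where $Y$ consists of the copies of the
other vertices of the two windows and of the vertices used by the walks. Here we use that the types between the two windows are given by $\beta=\alpha$. As $c_1=c_2$ on each window, we get a left turn and a right turn, contradicting Lemma~\ref{glue}.
\end{proof}

Fix $W$ and $A$ satisfying both claims. As there is no defect, $f_z$ is constant on $A_z$ and the sets $A_z$ form a chain. Choose a linear order $\prec$ on $A$ in which they are initial segments. For $z\in a+W$ we have $a\notin A_z$, and so
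\begin{equation}\label{order}
c(a+u,b+v)=\alpha(u,v)\qquad\text{for }a\prec b\text{ and }u,v\in W.
\end{equation}

Give an initial segment $\sigma$ the mass $\mu\{z:A_z=\sigma\}$. The masses sum to at most 1. Choose finitely many initial segments so that the masses of the others sum to less than $\mu(A)/2$. They divide $A$ into $\prec$-intervals. For one of these, $J$, the initial segments
that cut $J$ have total mass less than $\mu(J)/2$. Call $z$ a {\it hit} if it splits a layer of $W^\circ$ on $J$.

Suppose that $a<b$ are numerically consecutive in $J$ and no hit lies between $a+W$ and $b+W$. By (\ref{order}), any $L$ consecutive layers of $W^\circ$ in these two windows, together with the track between them, give a loop. This contradicts Lemma~\ref{glue}.

So the first hit $z(a)$ after $a+W$ comes before the next such set. The stretches from $a+W$ to $z(a)$ are disjoint, so those $a$ whose stretch is longer than $t$ have measure at most $1/t$. For large $t$, the hits ending the other stretches thus have measure greater than $\mu(J)/2$.
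They must define infinitely many sets $A_z$. Choose $a_n\in J$ and $z_n=z(a_n)$ with $z_n-a_n$ constant and $A_{z_n}$ strictly monotone. Choose $t_n\in J$ in exactly one of $A_{z_n}$ and $A_{z_{n+1}}$. After passing to a subsequence, we have the following:
\begin{itemize}
\item $a_n$ and $t_n$ are $\prec$-monotone, and the order of $a_m$ and $t_n$ depends only on the sign of $m-n$;
\item for a fixed $u\in W^\circ$, the value $c(z_n,t_m+u)$ for $m<n$ differs from that for $m>n$.
\end{itemize}
Make the same choices using the last hit before $a+W$, and derive a 2-frame from both sequences together. In it, $z\sim_2t+u$.

By Claim~\ref{split}, some $L$ consecutive layers of $W^\circ$ are split by neither of the two hits. Their copies in the chosen windows form a tube, with $Y$ formed by the other layers of $W$ and the two stretches. This follows from (\ref{order}) and the definition of a hit.
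If $u$ is to the left of the tube, then the walk from $a$ through $z$ and $t+u$ gives a loop. Suppose $u$ is to the right. If all $a_m$ lie on one side of all $t_n$, then this walk gives a right bridge by (\ref{order}).

Otherwise the two sequences interleave, so $c_2(z,a+u)\ne c_2^*(z,a+u)$. Reverse $c_2$ if necessary, so that $c_2=\alpha$ on $a+W$. Since $\Sigma_1(z,a+u)$ is a singleton, there are arcs from all copies of $z$ to all copies of $a+u$, or conversely, whatever their first coordinates.
Such an arc, combined with the stretch between them, gives a right turn.

In the same way, the other sequence gives a loop, a left bridge or a left turn. This contradicts Lemma~\ref{glue} and proves Lemma~\ref{flat}.
\end{proof}

Lemma~\ref{flat} says that deriving a frame always produces a new scheme. We now derive frames many times and show that some scheme must nevertheless recur. Put
$$\rho=\max(3L,L_0),\qquad r=N(\rho),\qquad R_0=N(r+\rho),\qquad R=R_0+r+2\rho.$$

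\begin{dfn}
A {\it guard of level $l$} for a vertex $o$ is a finite set $F\ni o$, connected in $\sim_l$, with a sequence $o=x_0,\ldots,x_t$ in $F$ and two {\it marked} $\sim_l$-paths of $L_0$ vertices in $F$. Distances being measured in $(F,\sim_l)$, we require that
\begin{enumerate}
\item for each $i<t$, either $x_i\sim_{l-1}x_{i+1}$, or both lie on a closed $\to_l$-walk in $F$ whose vertices are at distance at least $r$ from $o$ and at most $\rho$ from each other;
\item $x_t$ is at distance at least $R_0$ from $o$;
\item one marked path is within distance $\rho$ of $o$, and the other is within distance $r+\rho$ of $x_t$.
\end{enumerate}
The guard is {\it twisted} if $c_{l+1}$ differs from $c_l$ and from $c_l^*$ on each marked path.
\end{dfn}

\begin{lem}\label{tower}
There is $b$ such that, for every $n$, some admissible $n$-frame has a vertex with twisted guards of all levels $2,\ldots,n-1$, each with at most $b$ vertices.
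\end{lem}
\begin{proof}
We construct inductively an admissible $l$-frame with an infinite induced $\sim_l$-path $Q_l$. Each $o\in Q_l$ will have guards of levels $2,\ldots,l$ and of size at most $b$. Those of level less than $l$ will be twisted, and the marked paths of level $l$ will be subpaths of $Q_l$ within $R$ steps of $o$.
For $l=1$ take any infinite admissible track.

Given $Q_l$, derive an $(l+1)$-frame by $\U$ from the translates of $Q_l$, carrying along the guards of every position. On the limit path, the guards of level $l$ are twisted by Lemma~\ref{flat}. This path has infinitely many types, so by Lemma~\ref{ball} it has finite subpaths $W$ whose ends are
arbitrarily far apart in $\sim_{l+1}$. Let $Q$ be a shortest $\sim_{l+1}$-path in $W$ between these ends.

Let $o\in Q$ be at distance more than $R$ from the ends of $W$ and from the ends of the excursions that are not tight. By Lemma~\ref{tight}, such vertices fill a long subpath of $Q$. Starting at $o$, list the vertices of height at most $r$ in their order along $W$, and stop at the first one whose distance from $o$ is at least $R_0$.
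By Lemma~\ref{tight}, this sequence makes the ball of radius $R$ about $o$ in $W$ a guard of level $l+1$, with marked paths on $Q$. If these guards can be shrunk to a size $b$ independent of $l$, then compactness gives $Q_{l+1}$.

Put $K=K(R)$. Consider finite subsets of induced $\sim_l$-paths in admissible $l$-frames, for all $l$, having at most $K$ types over $Z_{K+1}$. View them as structures whose unary data are these types and whose pair data are the sets $\Sigma_l(u,v)$. They form a class $\mathcal B$ containing our balls.
In its members, each vertex lies in at most two pairs whose set is not a singleton.

A long $K'$-path of $\mathcal B$ has a long factor whose letters all recur many times later, and on this factor the scheme takes only singleton values. The scheme of a track of $\mathcal B$ also takes only singleton values. In either case choose copies of the vertices one at a time along the path,
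giving consecutive vertices a type different from that of the scheme whenever possible. A $K'$-path of $\mathcal B$ thus yields one of $\X$, and a track of $\mathcal B$ yields a track of $\J_{K+1}$ with at most $K$ types. So $\mathcal B$ is short and its tracks have bounded length.

By Theorem~\ref{lwqo} below, whose proof does not use the present subsection, $\mathcal B$ is lwqo. Label the vertices of $Q$ by their positions relative to $o$. Label all vertices by their letters for $c_{l+1}$ and by the table of these letters. Being a guard with marked paths on $Q$ depends only on the labelled structure.
Each such guard therefore contains a copy of one of finitely many minimal ones, which gives $b$.
\end{proof}

\begin{thm}\label{tracks}
If a short subclass of $\C$ contains arbitrarily long tracks, then $\C$ has a lock.
\end{thm}
\begin{proof}
Under the assumption of this subsection, take $n$ large and twisted guards $F_l$ for $o$ as in Lemma~\ref{tower}. Put $B_l=F_2\cup\cdots\cup F_l$. For $1\le l\le n-2$, let $X_l$ consist of those copies of vertices of $B_{l+1}$ whose last nonzero coordinate is the $l$-th.
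Put $V_l=X_1\cup\cdots\cup X_l$. By Lemma~\ref{ball}, $V_l$ has at most $K(b)$ types over $V_{n-2}\setminus V_{l+1}$. Apply Lemma~\ref{module} in $V_{n-2}$ with $m$ large. The colour of a copy of $u$ depends only on $u$. For $l>a_0$ and $u,v\in B_{l+1}$,
\begin{equation}\label{closed}
\text{if $C_i\cap X_l$ contains a copy of $u$ and $u\sim_lv$, then it contains a copy of $v$.}
\end{equation}
Indeed, the copy of $u$ distinguishes two nearby copies of $v$, while a vertex of $V_{a_0}$ of the same colour does not.

Let $l_i$ be the least $l$ for which $C_i\cap X_l$ contains no copy of $o$, so that $a_i<l_i\le a_{i+1}+1$. Since $m$ is large, there are $i'\le i-3$ such that, for $l=l_i$ and $l'=l_{i'}$, the coloured guards $F_l$ and $F_{l'}$ are isomorphic.
That is, a bijection $u\mapsto u'$ preserves colours, $o$ and the marked paths, and takes $\Sigma_{l-1},c_l$ to $\Sigma_{l'-1},c_{l'}$. Note that $l'+1<l$ and that every $u'$ has a copy in $X_{l'-1}\subseteq C_i$.

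Let $I$ be the set of vertices of $F_l$ with a copy in $C_i\cap X_{l-1}$. It contains $o$, and by (\ref{closed}) it is closed under $\sim_{l-1}$ within $F_l$. Also by (\ref{closed}), no vertex of $B_l$ has a copy in $C_i\cap X_l$. Since $C_i$ is a module, for $u\in I$ we obtain
\begin{align}
c_l(u,w)=c_l(u',w),\quad c_l(w,u)=c_l(w,u')&\qquad(w\in B_l),\label{twin}\\
\Sigma_{l-1}(u,w)=\{c_{l-1}(u',w)\}&\qquad(w\in F_l\setminus I).\label{out}
\end{align}
In particular,
\begin{equation}\label{same}
c_l(u',v')=c_l(u,v)=c_{l'}(u',v')\qquad(u,v\in I).
\end{equation}

We now work in the frame obtained from the first $l$ levels, whose scheme is $c_l$. Call a copy {\it low} if its coordinates $l'+1,\ldots,l-1$ vanish. A {\it jump at $v$} is a directed walk between low copies of $v$ which increases coordinate $l'$ by at least 1.

Each marked path of $F_{l'}$ supports a jump at each of its vertices. Indeed, we can follow the path, and if $c_l\ne c_{l'}$ on it, then a single arc increases coordinate $l'$ arbitrarily. Otherwise $c_l$ differs on it from both $c_{l'+1}$ and $c_{l'+1}^*$. Then one arc raises coordinate $l'+1$ from 0 to 1, and another
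lowers it to 0 while setting coordinate $l'$ arbitrarily.

Let $I_0$ be the component of $o$ in $(I,\sim_l)$, and trace the sequence $x_0,\ldots,x_t$ of $F_l$. There are two cases.

{\it Case 1: one of its closed walks contains both a vertex $x\in I_0$ and a vertex outside $I$.} Traverse this walk from $x$. Replace each $u\in I$ by a low copy of $u'$, and each $w\notin I$ by a copy of $w$ with positive coordinate $l-1$. Steps inside $I$ can be made arcs by (\ref{same}), and steps outside $I$ by the definition of $\to_l$.
By (\ref{twin}) and (\ref{out}), steps leaving or entering $I$ are arcs for every choice of such copies. This gives a jump at $x'$ inside the balls of radius $\rho$ about $x$ and $x'$. Here $x$ is at distance at least $N(\rho)$ from $o$ in $F_l$.

{\it Case 2: otherwise.} Then $x:=x_t$ is in $I_0$. The second marked path gives a jump at $x'$ inside the ball of radius $r+\rho$ about $x'$. Here $x$ is at distance at least $N(r+\rho)$ from $o$ in $F_l$.

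In both cases there is also a jump at $o'$ inside the ball of radius $\rho$ about it. Let $S'$ be the image of a shortest path from $o$ to $x$ in $I_0$. It is an induced path of $\sim_{l'}$. By Claim~\ref{gap}, it has $L$ consecutive vertices which are neither in nor $\sim_l$-adjacent to the balls just named.
Take their low copies as layers. Let $Y$ consist of the low copies of the rest of $S'$ and all copies of the balls. By (\ref{same}) this is a tube, and the copies of a lift of these $L$ vertices, ordered by coordinate $l$ and then by coordinate $l'$, form a bundle. This remains true if the coordinates below $l'$ are translated separately
for each value of coordinate $l'$.

Follow $S'$ from the tube to $x'$, jump, and follow it back. After such a translation, this is a right turn. The jump at $o'$ gives a left turn in the same way. Lemma~\ref{glue} yields a lock.
\end{proof}

\section{Well-quasi-ordered classes}\label{pos}

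\subsection{Short classes without long tracks}
The next lemma is a version, for short classes of binary structures, of the Separator Lemma of \cite{DMT}.

\begin{lem}\label{chain}
Let $\X$ be short and have no track with $r$ vertices. For each $n$, every sufficiently large set $W$ in a finite $G\in\X$ admits a chain $V_1\subseteq\cdots\subseteq V_n$ as in Lemma~\ref{module}, with $K=K(r)$, such that each $V_{a+1}\setminus V_a$ meets $W$.
\end{lem}
\begin{proof}
Otherwise take an ultraproduct $(U,W)$ of counterexamples with $|W|\to\infty$. Let $\Omega$ be the compact space of ultrafilters on the internal subsets of $U$. Write $p\sim q$ if, for all $A\in p$ and $B\in q$, the pairs of distinct vertices in $A\times B$ have more than one type. This relation is
symmetric and closed, and principal ultrafilters have no neighbours. If $p\sim q$ and $B\in q$, then the set of vertices distinguishing two vertices of $B$ belongs to $p$.

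Take a finite rooted tree of nonprincipal ultrafilters in $(\Omega,\sim)$ and a finite $Z\subseteq U$. Choose disjoint sets $A_p\in p$, each avoiding $Z$ and having one type over $Z$, with constant types between nonadjacent nodes. Working from the leaves, shrink them so that
each vertex of $A_p$ distinguishes two vertices of $A_q$ for each child $q$. Select a vertex at the root and, recursively, such pairs. Add the selected vertices to $Z$ and repeat. Ramsey's theorem gives a frame over the original $Z$ in which $c(u,v)$ depends on $v$ only through its node.
By (\ref{P}) the tree lifts to this frame, and an induced path lifts to a track.

Hence the component $C$ of a nonprincipal ultrafilter containing $W$ has diameter less than $r$, and so is closed. By Lemma~\ref{ball}, its members have at most $K(r)$ limit types over $U$.

Let $A$ be an internal set belonging to all members of $C$. By compactness, each $p\in C$ contains a set $B_p\subseteq A$ no two vertices of which are distinguished from outside $A$. Finitely many of these sets cover $C$. Their union has at most $K(r)$ types over the complement of $A$, and it still belongs to all members of $C$ after
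we remove from it a vertex of $W$. Iterating from $A=U$ gives an internal chain of length $n$. By \L o\'s's theorem, some counterexample has such a chain.
\end{proof}

We use two known results. The {\it cut-rank} of $A\subseteq V(G)$ is the rank over $GF(2)$ of the adjacency matrix between $A$ and its complement.

\begin{thm}[Oum and Seymour \cite{OS}]\label{os}
In a graph class of unbounded clique-width there are arbitrarily large vertex sets $W$ such that every set $A$ has cut-rank at least $\min(|W\cap A|,|W\setminus A|)$.
\end{thm}

\begin{thm}[Dumas and Lopez {\cite[Theorems 5 and 6]{DL}}]\label{dl}
If a hereditary graph class of bounded clique-width is not lwqo, then it existentially transduces all paths. Thus one existential first-order formula $\varphi(x,y)$, using finitely many vertex labels, defines the edge sets of arbitrarily long paths in labelled members of the class.
\end{thm}

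\begin{thm}\label{lwqo}
A short class whose tracks have bounded length is lwqo.
\end{thm}
\begin{proof}
Encode $G$ by a graph $\Gamma(G)$, much as permutations are encoded in \cite{KL}. Replace each vertex $v$ by a clique consisting of a centre and of vertices $v_\sigma^+,v_\sigma^-$ for $\sigma\in\Sigma$. Join $u_\sigma^+$ to $v_\sigma^-$ when $G(u,v)=\sigma$. An embedding which preserves these roles maps cliques to cliques.
So it suffices to prove that the induced subgraphs of the graphs $\Gamma(G)$ form an lwqo class.

Let $W$ be a large vertex set in such a graph. Apply Lemmas~\ref{chain} and \ref{module} to its projection, keep every second module, and add roles and any labels to the colours. We obtain a bounded number of colours and many modules $C_1\subset C_2\subset\cdots$, each difference of which meets $W$.
Modules have bounded cut-rank, so the clique-width is bounded by Theorem~\ref{os}.

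Suppose $W$ is the vertex set of a long path defined by $\varphi$ as in Theorem~\ref{dl}. For each $i$, choose an edge $x_iy_i$ of the path such that $C_i\setminus C_{i-1}$ contains $x_i$ but not $y_i$. Add the witnesses of $\varphi$ to this edge. One of $C_i$, $C_{i-1}$ divides the resulting tuple into an inner and an outer part, separating $x_i$ from $y_i$.
For many indices, the division and the coloured inner part are the same up to isomorphism. If $i<j$ are two of these, then the inner part for $i$ together with the outer part for $j$ is isomorphic to the tuple for $j$. Hence the last $y_j$, or the first $y_i$, is adjacent on the path to many of the distinct vertices $x_1,x_2,\ldots$ This is impossible.
\end{proof}

Call a class {\it $r$-shallow} if in its frames all shortest directed paths have fewer than $r$ vertices. This condition excludes finitely many frames with $r$ vertices. A frame belongs to $\C$ as soon as $k$ of its copies do, so it is decidable whether $\C$ is $r$-shallow.

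\begin{cor}\label{shallow}
An $r$-shallow class contains no periodic path, and if it is finitely defined, then it is lwqo. If $\C$ has no lock, then every subclass containing no periodic path is $r$-shallow for some $r$.
\end{cor}
\begin{proof}
Distant translates of an interval of a periodic path form a frame with a long shortest directed path. So do distant translates of the directed path obtained by following a long track. An $r$-shallow class therefore has neither periodic paths nor long tracks. If it is finitely defined, it is short, and Theorem~\ref{lwqo} applies.

For the second statement, the subclass is short by Lemma~\ref{nolock}, and its tracks are bounded by Theorem~\ref{tracks}. A directed path in one of its frames is connected in $\sim_1$, so it lies in a ball of bounded radius. By Lemma~\ref{ball} it has boundedly many letters. If it is a shortest path, its length is therefore bounded.
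\end{proof}

\subsection{Classes without locks}
We list a pendant segment as $s_0,s_1,\ldots$, towards an undisturbed end, and call $s_0$ its {\it root}. Thus no outside vertex distinguishes $s_j$ and $s_{j+p}$ for $j\ge1$.

\begin{lem}\label{meet}
Let $S$ be a pendant segment of period $p$ with at least $2p+2$ vertices. Suppose $S$ meets a bare segment $R=(r_0,r_1,\ldots)$ of period $p'$, listed in either direction. If $S$ avoids the first $p'+2$ vertices of $R$, then its first vertex on $R$ is its root.
Moreover, $S$ contains one of the first or last $p'+2$ vertices of $R$.
\end{lem}
\begin{proof}
Let $r_y$ be the first vertex of $S$ on $R$. It is the only vertex of $S$ distinguishing $r_{y-1-p'}$ and $r_{y-1}$, which lie outside $S$. But each vertex of $S$ other than the root has the same type over the complement of $S$ as some other vertex of $S$. So $r_y=s_0$.

If $S$ avoids both ends, it follows that $S\cap R=\{s_0\}$. Then $s_1$ and $s_{1+p}$ do not distinguish $r_{y-p'}$ from $r_y$. So $r_{y-p'}$ distinguishes $s_1$ and $s_{1+p}$, as $s_0$ does, a contradiction.
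\end{proof}

\begin{dfn}
A {\it certificate} for $\C$ consists of positive integers $p,d,r$ and a finite, possibly empty, list of periodic paths $P_i$ of period $p$. With $m=\lambda+d+4$ and $M=5m^3$, we require that
\begin{enumerate}
\item the disturbed interior positions of any $P_i$-segment in a member of $\C$ differ by at most $d$;
\item no $P_i$-segment in a member of $\C$ is a lock;
\item the class $\mathcal D$ of members of $\C$ having no $P_i$-segment with $M$ vertices, for any $i$, is $r$-shallow.
\end{enumerate}
\end{dfn}

Certificates can be checked. A violation of the first condition needs at most two outside vertices, so it is detected by a finite automaton. A lock remains a lock if we keep at most two disturbing vertices at each end and pump it down to $b-a<\lambda+p$. So the second condition is a finite check, as is the third.

\begin{lem}\label{sound}
A class with a certificate is wqo.
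\end{lem}
\begin{proof}
All segments in this proof are segments of the paths $P_i$. In $G\in\C$, choose a family of disjoint pendant segments, each with at least $m$ vertices, maximizing $\sum(|S|-m)$. Call the first $m$ vertices of each member its {\it stub}. Let $H$ be obtained from $G$ by deleting the other vertices of the members.
Then $G$ is determined by $H$, the stubs and the lengths of the members.

We claim that $H\in\mathcal D$. Otherwise, by condition 1, $H$ has a segment with at least $2m^3$ vertices which is bare in $G$. By Lemma~\ref{meet}, at most $2p+4$ stubs meet it. So it has a subsegment $R'$, with more than $m$ vertices, avoiding the family. By condition 2, a maximal bare extension of $R'$ is pendant.
Hence there is a pendant segment $R=(r_0,r_1,\ldots)$ beginning with $R'$.

Let $S$ be a member meeting $R$. By Lemma~\ref{meet}, $s_0\in R$. Suppose that $s_j=r_y$ and that at least $2p+2$ vertices of $S$ follow $s_j$. If none of them were in $R$, then $r_{y-p}$ would distinguish $s_{j+1}$ and $s_{j+1+p}$, as $r_y$ does, which is impossible. So Lemma~\ref{meet}, applied to $s_{j+1},s_{j+2},\ldots$, gives $s_{j+1}\in R$.
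Thus $|S\setminus R|\le2p+1<m$. Replacing all members that meet $R$ by $R$ increases the sum. This contradiction proves the claim.

Label each stub vertex by its path $P_i$, its direction, its residue, its index in the stub, and the length of the member. Lengths are ordered as integers, and the other labels by equality. As $\mathcal D$ is lwqo, any infinite sequence in $\C$ has an earlier $G$ and a later $G'$ with a labelled embedding $H\to H'$.
If stubs are mapped onto stubs, this extends to an embedding $G\to G'$.

Let $r_0,\ldots,r_{m-1}$ be the image of a stub. By condition 1 and the choice of $m$, there are $p+2$ consecutive indices $j>p$ for which no vertex outside the image distinguishes $r_{j+1}$ and $r_{j+1+p}$. For such $j$, let $r_j=s_j$ lie in the stub $S$, and suppose $r_{j+1}\notin S$.
Then neither $r_{j+1}$ nor $r_{j+1+p}$ distinguishes $s_{j-p}$ from $s_j$. So $s_{j-p}$ distinguishes these two vertices, as $r_j$ does. Hence it lies in the image and equals $r_{j-p}$, contradicting (\ref{next}).

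Therefore $p+2$ consecutive vertices $r_x,\ldots,r_y$ lie in one stub $S$. If $r_{y+1}$ exists, it distinguishes $s_{y-p}$ and $s_y$. If $r_{x-1}$ exists, it distinguishes $s_x$ and $s_{x+p}$. So these vertices lie in $S$ too, and by induction the whole image is $S$.
\end{proof}

\begin{lem}\label{complete}
If $\C$ has no lock, then it has a certificate.
\end{lem}
\begin{proof}
For each periodic path $P\in\C$, choose a period as in Lemma~\ref{nolock}(a). Choose $M_P$ so that, in members of $\C$, each $P$-segment with $M_P$ vertices contains a long bare subsegment. Such a segment then meets a long pendant $P$-segment.

Forbid the $P$-segments with $M_P$ vertices for all $P$. The resulting subclass has no periodic path, so by Corollary~\ref{shallow} it is $r'$-shallow for some $r'$. Only finitely many frames have to be excluded for this, so finitely many paths $P_i$ suffice.
Consequently each periodic path $P'\in\C$ contains a $P_i$-segment $S_0$ with $M_{P_i}$ vertices, for some $i$.

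In fact $P'$ contains arbitrarily long $P_i$-segments. Take a huge finite interval of $P'$ centred at $S_0$, and in it a long pendant $P_i$-segment $S$ meeting $S_0$. If $|S|$ were bounded, some subinterval containing $S_0$ would have its first and last $p'+2$ vertices outside $S$, where $p'$ is the period of $P'$.
Subintervals are bare, so this contradicts Lemma~\ref{meet}.

Now choose a common period $p$ of the $P_i$, and a number $d$, by Lemma~\ref{nolock}(a). We have just shown that $\mathcal D$ contains no periodic path. By Corollary~\ref{shallow}, it is $r$-shallow for some $r$.
\end{proof}

Theorem~\ref{lock} and Lemmas~\ref{sound} and \ref{complete} give the main result of the paper.

\begin{thm}\label{main}
Let $\C$ be a class of structures in a finite signature of unary and binary relations, defined by finitely many forbidden induced substructures. The following are equivalent:
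\begin{enumerate}
\item $\C$ is well-quasi-ordered;
\item $\C$ has no lock;
\item $\C$ has a certificate.
\end{enumerate}
Also, $\C$ is lwqo if and only if it contains no periodic path. Both wqo and lwqo are decidable from the list of forbidden structures.
\end{thm}
\begin{proof}
The three results just named give $1\Rightarrow2\Rightarrow3\Rightarrow1$. To decide wqo, search in parallel for a finite member with a lock and for a certificate. Exactly one search succeeds.

If $\C$ contains no periodic path, then by pumping it has no lock. So by Corollary~\ref{shallow} it is $r$-shallow for some $r$, and lwqo. We saw in Section~\ref{neg} that a class containing a periodic path is not lwqo. Membership of a given periodic path in $\C$ is decided by one long interval.
To decide lwqo, search in parallel for a periodic path in $\C$ and for an $r$ such that $\C$ is $r$-shallow.
\end{proof}

Graphs, tournaments and pairs of linear orders are themselves defined by forbidden structures with at most three vertices. We therefore conclude the following.

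\begin{cor}
Well-quasi-ordering is decidable for classes of graphs with finitely many forbidden induced subgraphs, for classes of tournaments with finitely many forbidden subtournaments, and for finitely based permutation classes.
\end{cor}

\end{document}
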